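\documentclass[reqno,oneside,11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\K}{\mathbf{K}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\cNS}{c-NS}
\DeclareMathOperator{\QAlb}{QAlb}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
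\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title{Strong rigidity of periodic points for loxodromic automorphisms of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in characteristic zero and in any dimension, two automorphisms of a normal affine variety with dynamical degrees $\lambda_1>\lambda_2$ have a Zariski dense set of common periodic points if and only if they share an iterate, unless the variety is the algebraic torus or its quotient by inversion. The case of surfaces is a conjecture of Abboud. We use the periodic points to define a height on rational functions, and we prove that it bounds the height of their value at a valuation at infinity. This forces a relation between formal B\"ottcher coordinates, to which we apply an algebraicity criterion.
\end{abstract}
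\maketitle
\tableofcontents

\section{Introduction}

\subsection{Loxodromic automorphisms}
Let $F$ be an algebraically closed field of characteristic zero and let $X$ be a normal affine variety over $F$ of dimension $n\geq 2$. The dynamical degrees of $f\in\Aut(X)$ are
\begin{equation}
\lambda_j(f):=\lim_m\left(((f^m)^*L)^j\cdot L^{n-j}\right)^{1/m},\qquad 0\leq j\leq n,
\end{equation}
where $L$ is an ample divisor on a completion of $X$ and the intersection is computed on the graph of $f^m$. They are $\geq 1$, they form a log-concave sequence, and $\lambda_j(f^{-1})=\lambda_{n-j}(f)$; see \cite[\S1]{DaF21}. We say that $f$ is \emph{loxodromic} if the inequality $\lambda_1>\lambda_2$ holds for $f$ or for $f^{-1}$.

For $n=2$ this is the usual condition $\lambda_1(f)>1$. For $n=3$ it means $\lambda_1(f)\neq\lambda_1(f^{-1})$. In these two dimensions the loxodromic automorphisms are therefore exactly the cohomologically hyperbolic ones. There are examples in every dimension, such as the shift-like maps $(x_2,\dots,x_n,x_1+x_n^2)$ of \cite{BP98}. No regularity at infinity is required. For instance, the automorphism $(y,z,x+yz^2)$ of $\A^3$ has $\lambda_1=1+\sqrt2$ and $\lambda_2=2$, so it is loxodromic and none of its iterates is conjugate to a regular automorphism in the sense of Sibony.

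\subsection{Strong rigidity of periodic points}
Let $\Per(f)\subset X(F)$ be the set of periodic points of $f$. It is Zariski dense when $f$ is loxodromic, by a theorem of Xie \cite[Theorem 1.13]{Xie24} which holds for all cohomologically hyperbolic maps. We call $X$ \emph{exceptional} if it is isomorphic to $\G_m^n$ or to the quotient of $\G_m^n$ by the involution $z\mapsto z^{-1}$. Our main result is as follows.

\begin{bigthm}\label{A}
Let $X$ be a normal affine variety over $F$ which is not exceptional, and let $f,g\in\Aut(X)$ be loxodromic. The following are equivalent.
\begin{enumerate}
\item $\Per(f)\cap\Per(g)$ is Zariski dense.
\item $\Per(f)=\Per(g)$.
\item There exist $N,M\in\Z\setminus\{0\}$ such that $f^N=g^M$.
\end{enumerate}
\end{bigthm}

Statements of the type $(1)\Leftrightarrow(2)$ go back to Baker and DeMarco \cite{BD11} on $\P^1$ and to Yuan and Zhang \cite{YZ17} for polarised endomorphisms. Dujardin and Favre \cite{DuF17} proved $(1)\Leftrightarrow(3)$ for the affine plane over a number field. Abboud \cite{Abb24} proved $(1)\Leftrightarrow(2)$ for all affine surfaces, over any field. He obtained $(1)\Leftrightarrow(3)$, which he calls \emph{strong rigidity of periodic points}, for complex H\'enon maps and for some Markov surfaces. He conjectured that it holds in characteristic zero for every affine surface which is not an equivariant quotient of $\G_m^2$ \cite[Conjecture 1.1]{Abb24}. The case $n=2$ of Theorem \ref{A} proves this conjecture.

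There are also results under analytic hypotheses. Dujardin \cite{Duj26} treats pairs of automorphisms of $\C^2$ with the same equilibrium measure, outside the conservative case with connected Julia set. Vigny \cite{Vig26} treats regular automorphisms of $\C^n$ with the same forward Julia set.

\subsection{The exceptional varieties}
Both exceptions are needed, in every dimension. The companion matrix in $\GL_n(\Z)$ of the Pisot polynomial $T^n-T^{n-1}-\dots-1$ defines a loxodromic monomial automorphism of $\G_m^n$, and so does each of its conjugates in $\GL_n(\Z)$. The periodic points of all these maps are the torsion points. Two of them have no common iterate as soon as their sets of eigenlines differ. They commute with $z\mapsto z^{-1}$, so the same happens on the quotient.

\subsection{Symmetries of the set of periodic points}
The same proof describes all the automorphisms, loxodromic or not, which respect the periodic points of $f$.

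\begin{bigthm}\label{B}
Let $X$ be as in Theorem \ref{A} and let $f\in\Aut(X)$ be loxodromic. For $\gamma\in\Aut(X)$, the set $\gamma(\Per(f))\cap\Per(f)$ is Zariski dense if and only if $\gamma f^N\gamma^{-1}=f^{\pm N}$ for some $N\geq1$. These automorphisms form a group in which $\langle f\rangle$ has finite index.
\end{bigthm}

\begin{bigthm}\label{C}
Let $X$ be as in Theorem \ref{A}. The centraliser of a loxodromic automorphism of $X$ is virtually cyclic. If a subgroup of $\Aut(X)$ contains a loxodromic element and is not virtually cyclic, then its finite orbits are contained in a proper closed subset of $X$.
\end{bigthm}

For $\A^2$ the first assertion is due to Lamy \cite{Lam01}. The second one is an affine analogue, in all dimensions, of the theorem of Cantat and Dujardin on finite orbits in projective surfaces \cite{CD24}.

The three theorems apply to $\A^n$ for every $n\geq 2$, since an exceptional variety is singular or has nonconstant units. They also apply to the Markov surface $x^2+y^2+z^2=xyz+D$ for every $D\neq4$; transcendental values of $D$ were treated in \cite[Theorem C]{Abb24}. We do not treat positive characteristic, nor automorphisms whose largest dynamical degree is $\lambda_p$ with $2\leq p\leq n-2$.

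\subsection{Plan of the paper}
The proofs for surfaces rest on Green functions and on a normal form at infinity, and we have neither in higher dimension. We work with one valuation instead.

After the preliminaries of \S\ref{sec:term} and \S\ref{sec:fg}, the first part of the paper is geometric. We prove degree estimates in \S\ref{sec:dyn} and characterise the torus in \S\ref{sec:torus}. In \S\ref{sec:val} we construct the eigenvaluation $\nu$ of $f$ and show that its residue field is the base field.

The second part is arithmetic. In \S\ref{sec:height} we show that the height of a rational function $Q$ along a generic sequence of periodic points has a limit $h_f(Q)$, and that this limit bounds the height of the residue of $Q$ at $\nu$. This inequality is the main new tool. We deduce in \S\ref{sec:bottcher} that an automorphism preserving $h_f$ is monomial in the formal B\"ottcher coordinates at $\nu$. In \S\ref{sec:alg} we show that if there are too many such automorphisms, then the logarithmic differentials of these coordinates are algebraic, which makes $X$ exceptional. The general strategy of algebraising a relation between B\"ottcher coordinates is due to earlier authors. It appears in \cite{FG22,Xie22} for polynomials, and in the proof by Gauthier and Zhang \cite{GZ26} of the dynamical Manin--Mumford conjecture for H\'enon maps.

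\section{Terminology}\label{sec:term}

A counterexample to one of the theorems would involve only countably many automorphisms. The sets of periodic points in the statements are countable unions of closed subsets, so their Zariski density does not depend on the algebraically closed field of definition. We may and do assume $F=\C$.

\subsection{Models and Cartier classes}
Put $A=\mathcal O(X)$ and $K=\C(X)$. Fix a closed embedding $X\subset\A^{n'}$, with coordinates $x_1,\dots,x_{n'}$, such that the closure $\ov X\subset\P^{n'}$ is normal and $x_1,\dots,x_n$ are algebraically independent. Let $L$ be the hyperplane section at infinity, and let $A_\delta\subset A$ be the space of functions with poles bounded by $\delta L$. Then $\dim A_\delta=O(\delta^n)$. For $1\leq a\leq n$ we write $\partial_a=\partial/\partial x_a$. If $w$ is a divisorial valuation of $K$, then $w(\partial_aQ)-w(Q)$ is bounded below on $K^\times$. Hence there are $q\in A\setminus\{0\}$ and $C>0$ with
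\begin{equation}\label{eq:deriv}
q\,\partial_aA_\delta\subset A_{\delta+C}\qquad\text{for all }a,\delta.
\end{equation}

A \emph{model} is a smooth projective variety $Y$ with a birational morphism $\pi:Y\to\ov X$. Its \emph{boundary} is $Y\setminus\pi^{-1}(X)$. A \emph{Cartier divisor} is an $\R$-divisor on some model, identified with its pullbacks. It is \emph{at infinity} if it is supported in the boundary. The numerical classes of Cartier divisors form the space $\cNS(X)=\varinjlim_Y\NS(Y)_\R$. We write $D_Y$ for the pushforward of a class $D$ to $Y$, and $D\leq D'$ if $D'-D$ is pseudo-effective. A linear form on $\cNS(X)$ is \emph{positive} if it is $\geq0$ on pseudo-effective classes. The group $\Aut(X)$ acts by pullback and preserves the order, the intersection numbers and the divisors at infinity.

We often use Siu's criterion \cite[Theorem 2.2.15]{Laz04}: if $M,N$ are nef classes on a projective variety of dimension $e$, then
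\begin{equation}\label{eq:siu}
M^e>e\,M^{e-1}\cdot N\quad\Longrightarrow\quad M-N\text{ is big}.
\end{equation}

\subsection{Divisors attached to functions}
All valuations are real valued and trivial on $\C$. If $w$ is a valuation of $K$ and $D$ is a Cartier divisor, then $w(D)$ is computed with a local equation of $D$ at the centre of $w$. For a finite tuple $\Phi$ of elements of $K$, let $N_\Phi$ be the pullback of the hyperplane at infinity under $[1:\Phi]$. It is nef and effective, and
\[
w(N_\Phi)=\max_i\,(0,-w(\Phi_i)).
\]
Thus $L=N_{(x_1,\dots,x_{n'})}$. For $Q\in K^\times$ and a rational number $s=a/b>0$ we put
\begin{equation}\label{eq:DQs}
D(Q,s):=N_{1/Q}+sL-\tfrac1bN_{(Q^{-b},x_1^a,\dots,x_{n'}^a)},\qquad w(D(Q,s))=\min\left(w(Q)^+,s\,w(L)\right).
\end{equation}
Both $D(Q,s)$ and $sL-D(Q,s)$ are effective, so $D(Q,s)$ is at infinity.

\section{Over a finitely generated field}\label{sec:fg}

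\subsection{Moriwaki heights}
Let $k\subset\C$ be a finitely generated field over which $X\subset \A^{n'}$ is defined, and let $t=(t_1,\dots,t_d)$ be a transcendence basis of $k$. For a tuple $\Phi$ in $k(X)$, let $\ov N_\Phi$ be the pullback under $[1:\Phi]$ of $\mathcal O(1)$ with the Weil metric. It is a nef hermitian line bundle on a normal projective arithmetic variety with function field $k(X)$. As before, we identify it with its pullbacks. A real number stands for the trivial bundle with the corresponding constant Green function. We call \emph{positive classes} the sums $\ov M$ of a constant $\geq 0$ and of nonnegative rational multiples of some $\ov N_\Phi$, and we denote by $M$ the underlying class in $\cNS(X)$. For positive classes put
\[
\langle\ov M_0\cdots\ov M_n\rangle:=\frac{\ov M_0\cdots\ov M_n\cdot\ov N_{t_1}\cdots\ov N_{t_d}}{[k:\Q(t)]}\geq0.
\]

The same formula in dimension zero, over $k(c)$, defines the Moriwaki height $h(c)=\langle\ov N_c\rangle$ of a tuple $c$ in $\ov k$; see \cite{Mor00}. It extends the Weil height on $\ov\Q$ and satisfies
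\begin{equation}\label{eq:heights}
h(1/a)=h(a),\qquad h(ab)\leq h(a)+h(b),\qquad h(a+b)\leq h(a)+h(b)+\log2.
\end{equation}
The projection formula gives $\langle\ov N_c\cdot\ov M_1\cdots\ov M_n\rangle=h(c)\,M_1\cdots M_n$ for $c\in k$. A positive class $\ov M$ has a height function $h_{\ov M}$ on a dense open subset of $X(\ov k)$, with $h_{\ov N_\Phi}(y)=h(\Phi(y))$. We write $h(y)$ for the height of the coordinates of $y$.

\subsection{The arithmetic Siu criterion}
Put $\ov H=\sum_i\ov N_{t_i}$. Every intersection number containing $\ov N_{t_i}^2$ vanishes; this is the Moriwaki condition. So $\ov H$ contributes neither to the heights nor to the products $\langle\,\cdot\,\rangle$. We write $\ov N\preceq\ov M$ if, for some $r\geq0$, a positive multiple of $\ov M-\ov N+r\ov H$ has a nonzero section of supremum norm $\leq1$.

\begin{lemma}\label{lem:arith}
Let $\ov M,\ov N$ be positive classes.
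\begin{enumerate}
\item If $\ov N\preceq\ov M$, then $N\leq M$, we have $h_{\ov N}\leq h_{\ov M}$ on a dense open subset, and $\langle\ov N\cdot\ov M_1\cdots\ov M_n\rangle\leq\langle\ov M\cdot\ov M_1\cdots\ov M_n\rangle$ for all positive classes $\ov M_i$.
\item If $M-N$ is big, then $\ov N\preceq\ov M+C$ for some constant $C$.
\item If $\langle\ov M^{n+1}\rangle>(n+1)\langle\ov M^n\cdot\ov N\rangle$, then $\ov N\preceq\ov M$.
\end{enumerate}
\end{lemma}

\begin{proof}
An effective class meets nef classes nonnegatively, which gives (1). For (2), take a nonzero section over $k$ of a multiple of $M-N$. Its poles do not dominate $(\P^1_\Z)^d$, so they are cleared by a section of a multiple of $\ov H$. The norm is then absorbed by $C$.

For (3) we use Yuan's theorem \cite[Theorem 2.2]{Yua08}: if $\ov M',\ov N$ are ample hermitian line bundles on an arithmetic variety of dimension $e$ and $\ov M'^e>e\,\ov M'^{e-1}\cdot\ov N$, then a multiple of $\ov M'-\ov N$ has a nonzero section of norm $<1$. As the inequality is strict, this extends to positive classes by smoothing the metrics and adding a small ample class to both terms. Take $e=n+d+1$ and $\ov M'=\ov M+r\ov H$. Then $\ov M'^e-e\,\ov M'^{e-1}\cdot\ov N$ is a polynomial in $r$ of degree at most $d$. Its coefficient of degree $d$ is a positive multiple of $\langle\ov M^{n+1}\rangle-(n+1)\langle\ov M^n\cdot\ov N\rangle$.
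\end{proof}

The lemma applies in the same way to subvarieties of $X$ defined over finite extensions of $k$.

\section{Dynamics of a loxodromic automorphism}\label{sec:dyn}

From now on $f\in\Aut(X)$ satisfies $\lambda:=\lambda_1>\lambda_2$, where $\lambda_j=\lambda_j(f)$. By log-concavity, $\lambda_j\leq\lambda_2$ for $j\geq2$. For a divisor or a class $D$ and $m\in\Z$ we write $D_m=(f^m)^*D$. We also put
\[
\deg_j(f^m)=L_m^j\cdot L^{n-j}=L^j\cdot L_{-m}^{n-j},\qquad d_m=\deg_1(f^m).
\]

\subsection{A recursive inequality}
The next lemma is a case of the inequalities of Matsuzawa--Wang \cite{MW22} and Xie \cite{Xie24}.

\begin{lemma}\label{lem:rec}
After replacing $f$ by a positive iterate, there is a rational number $\alpha$ with $\lambda_2<\alpha<\lambda$ such that $\alpha^{-1}L_1+\frac12L_{-1}-3L$ is big.
\end{lemma}

\begin{proof}
Choose a rational $\alpha<\lambda$ with $(\lambda/\alpha)^{n-1}\lambda_2<\lambda$. Then $\alpha>\lambda_2$. Put $M=\alpha^{-m}L_m+\frac12L_{-m}$. We have $M^n\geq2^{1-n}\alpha^{-m}d_{2m}=(\lambda^2/\alpha)^me^{o(m)}$. By \eqref{eq:siu} we have $L_m\leq Cd_mL$, so for $0\leq j\leq n-1$
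\[
\alpha^{-jm}L_m^j\cdot L_{-m}^{n-1-j}\cdot L\leq\left((\lambda/\alpha)^j\lambda_{j+1}\right)^me^{o(m)}\leq\lambda^me^{o(m)}.
\]
Hence $M^{n-1}\cdot L=o(M^n)$, and $M-3L$ is big for large $m$.
\end{proof}

The theorems are insensitive to iteration, so we assume the conclusion of Lemma \ref{lem:rec} from now on. We will use it through the following remark on positive numbers:
\begin{equation}\label{eq:alt}
\alpha^{-1}a_{m+1}+\tfrac12a_{m-1}\geq3a_m\quad\Longrightarrow\quad a_{m+1}\geq\alpha a_m\ \text{ or }\ a_{m-1}\geq2a_m.
\end{equation}
If the first alternative holds at $m$, then the second one fails at $m+1$.

\subsection{Subvarieties}
Intersection numbers with a subvariety $V\subset X$ are computed with its closure in a completion of $X$ on which the divisors are defined.

\begin{lemma}\label{lem:bezout}
Let $V\subsetneq X$ be an irreducible subvariety of dimension $e\geq1$ and degree $\leq\delta$. Then for $m\geq 0$
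\[
L\cdot L_{-m}^{e-1}\cdot V\leq\delta^{n-e}\deg_{n-e+1}(f^m)\leq\delta^{n-e}\lambda_2^me^{o(m)}.
\]
\end{lemma}

\begin{proof}
The set $V$ is cut out by polynomials of degree $\leq \delta$. So there is a chain $V=V_e\subset\dots\subset V_n=X$ in which $V_i$ is a component of a section of $V_{i+1}$ by a hypersurface of degree $\leq\delta$. Then $\delta L\cdot V_{i+1}-V_i$ is effective, and $L$, $L_{-m}$ are nef. This gives the first inequality. The second one holds because $n-e+1\geq2$.
\end{proof}

\begin{prop}\label{prop:prim}
Let $Z\subset X\times X$ be an irreducible subvariety which is periodic under $f\times f$ and dominates both factors. Then $\dim Z=n$ or $Z=X\times X$.
\end{prop}

\begin{proof}
Suppose $\dim Z=n+e$ with $0<e<n$. Take a very general point $(y,y')\in Z$, and let $V\subset X$ be a component through $y'$ of the fibre of $Z$ over $y$. Then $\dim V=e$. The varieties $f^m(V)$ have bounded degree, because they are components of fibres of the finitely many iterates of $Z$. As $y'$ is very general, none of them lies in the support of a fixed effective divisor representing the class of Lemma \ref{lem:rec}. So the positive integers $a_m=L_m\cdot L^{e-1}\cdot V$ satisfy \eqref{eq:alt} for all $m$. The second alternative cannot hold for all $m\geq0$, so the first one holds for all large $m$, and $a_m\geq c\alpha^m$ with $c>0$. But $a_m=L\cdot L_{-m}^{e-1}\cdot f^m(V)$, and this contradicts Lemma \ref{lem:bezout}.
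\end{proof}

\begin{cor}\label{cor:prim}
If a dominant map $p:X\dashrightarrow B$ semiconjugates an iterate of $f$ to a rational self-map of $B$, then $\dim B\in\{0,n\}$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:prim} to the component of the closure of $\{p(y)=p(y')\}$ which contains the diagonal.
\end{proof}

\section{The algebraic torus}\label{sec:torus}

We say that $X$ has \emph{independent boundary} if the components of the boundary of a model $Y$ are linearly independent in $\NS(Y)_\R$. This does not depend on $Y$: pullback is injective on divisors, and a nonzero exceptional divisor is never numerically trivial. For surfaces, the next statement is contained in \cite[\S10]{Abb23}.

\begin{prop}\label{prop:torus}
If $X$ does not have independent boundary, then $X\simeq\G_m^n$.
\end{prop}

\begin{proof}
Let $U\to X$ be the functorial resolution, to which $f$ lifts. Let $U\to G=\QAlb(U)$ be the quasi-Albanese morphism. The toric part of $G$ is nontrivial, because its dimension is the rank of the group of numerically trivial divisors at infinity \cite{Ser59}. The map $f$ induces an automorphism of the variety $G$ which preserves the closure $V$ of the image of $U$. Let $G_0$ be the identity component of the stabiliser of $V$. Then $V/G_0$ is of logarithmic general type \cite{Abr94}, so its automorphism group is finite \cite[Chapter 11]{Iit82}. Since $f$ has infinite order, $X\dashrightarrow V/G_0$ is not generically finite. By Corollary \ref{cor:prim}, $V/G_0$ is a point, so $V=G$. The same corollary shows that $\dim G=n$, and then that the abelian quotient of $G$ is trivial. As $X$ is normal, we get an equivariant generically finite morphism $X\to G=\G_m^n$.

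There is no periodic hypersurface in $G$. Otherwise a power of the linear part of $f$ would preserve its Newton polytope up to translation. A further power would fix a nontrivial character, which contradicts Corollary \ref{cor:prim}.

Let $G'$ be the normalisation of $G$ in $K$. The branch locus of $G'\to G$ is invariant and of pure codimension one, so it is empty. Thus $G'$ is a torus on which $f$ acts, and it has no periodic hypersurface either. The prime divisors of $G'$ along which some element of $A$ has a pole form a finite invariant set, which must be empty. Hence $A=\mathcal O(G')$.
\end{proof}

\begin{cor}\label{cor:torus}
Let $X'\to X$ be a finite Galois cover, with $X'$ normal, to which $f$ lifts as an automorphism. If $X'$ does not have independent boundary, then $X$ is exceptional.
\end{cor}

\begin{proof}
The lift has the same dynamical degrees as $f$, so $X'\simeq\G_m^n$. An iterate of the lift commutes with the Galois group; let $M\in\GL_n(\Z)$ be its linear part. The characteristic polynomial of $M$ is irreducible by Corollary \ref{cor:prim}. The $j$-th dynamical degree of a monomial map is the product of the $j$ largest moduli of its eigenvalues \cite{FW12}. So $M$ has a single eigenvalue of largest modulus, which is real. The commutant of $M$ is therefore a number field with a real embedding, and the linear parts of the Galois group lie in $\{\pm1\}$. The quotient of $X'$ by the translations in the Galois group is a torus. On it, the rest of the group acts trivially or by an involution $z\mapsto az^{-1}$, which is conjugate to $z\mapsto z^{-1}$.
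\end{proof}

\section{A valuation at infinity}\label{sec:val}

\subsection{Spectral property of the dynamical degree}
Fix $\rho$ with $\lambda_2<\rho^2<\lambda$. The following is a form of the spectral gap theorem of Dang and Favre \cite{DaF21}. We give a proof because we need the dependence on $s$ in (2).

\begin{prop}\label{prop:spectral}
There is a positive linear form $\ell$ on $\cNS(X)$, with $\ell(L)=1$ and $\ell\circ f^*=\lambda\ell$, which has the following properties.
\begin{enumerate}
\item For every positive linear form $\beta$ there is $c\geq0$ such that $\lambda^{-m}\beta(D_m)\to c\,\ell(D)$ for all $D$. Moreover $\lambda^{-m}d_m$ has a positive limit.
\item For every model $Y$, every norm on $\NS(Y)_\R$ and every $B>0$, there is a constant $C$ as follows. Let $0<s\leq1$ and let $D$ be a difference of two nef classes $\leq BL$, with $-sL\leq D\leq sL$ and $\ell(D)=0$. Then $\|(D_m)_Y\|\leq C\sqrt s\,\rho^m$ for all $m\geq0$.
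\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $L_{-1}$ is defined on $Y$. Fix an ample class $H$ on $Y$, and numbers $\sqrt{\lambda_2}<\rho_1<\rho_2<\rho$. Let $D$ be as in (2), without the condition on $\ell$. Note that every class is a multiple of such a $D$, for some $B$.

Define $q_m$ by asking that $\Delta=D_m-q_mL_m$ satisfy $\Delta\cdot H^{n-1}=0$. Then $|q_m|\leq s$. The class $\Delta$ lies between $-2sL_m$ and $2sL_m$, and it is a difference of two nef classes $\leq(B+1)L_m$. Therefore
\[
|\Delta^2\cdot H^{n-2}|\leq4s(B+1)\,L_m^2\cdot H^{n-2}\leq Cs\rho_1^{2m}.
\]
For the form $(M,N)\mapsto M\cdot N\cdot H^{n-2}$, the classes $\Delta_Y$ and $\Delta-\Delta_Y$ are orthogonal to each other and to $H$. By the Hodge index theorem this form is negative semidefinite on $H^\perp$, and negative definite on $H^\perp\cap\NS(Y)_\R$. So $\|\Delta_Y\|\leq C\sqrt s\rho_1^m$.

Put $p_m=D_m\cdot L^{n-1}/d_m$. We have
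\[
p_m-q_m=\Delta_Y\cdot L^{n-1}/d_m,\qquad p_{m+1}-q_m=\Delta_Y\cdot L_{-1}^{n-1}/d_{m+1}.
\]
Since $d_m=\lambda^me^{o(m)}$, the sequence $p_m$ has a limit $\ell(D)$, and $|q_m-\ell(D)|\leq\sqrt s(\rho_1/\lambda)^me^{o(m)}$ uniformly in $D$. As $\|(L_m)_Y\|\leq Cd_m$, we get
\begin{equation}\label{eq:gap}
\|(D_m-\ell(D)L_m)_Y\|\leq C\sqrt s\,\rho_2^m.
\end{equation}
This proves (2). The form $\ell$ is positive and $\ell(L)=1$. Also $\ell(L_1)=\lim d_{m+1}/d_m$, so this limit is $\lambda$, and $\ell\circ f^*=\lambda\ell$.

Suppose now that $\ell(D)=0$, and write $D=M-N$ with $M,N$ nef. For $\tau=\rho^m$ we have
\[
(\tau L+M_m)^n-n(\tau L+M_m)^{n-1}\cdot N_m=\tau^nL^n+n\tau^{n-1}D_m\cdot L^{n-1}+O\Big(\sum_{j\geq2}\tau^{n-j}\deg_j(f^m)\Big).
\]
By \eqref{eq:gap} this is positive for large $m$. Applying \eqref{eq:siu} to $D$ and to $-D$ gives $-\rho^mL\leq D_m\leq\rho^mL$. So $\beta(D_m)=O(\rho^m)$ for every positive $\beta$. With $D=L_1-\lambda L$ this yields $\beta(L_m)=c\lambda^m+O(\rho^m)$, and the first part of (1) follows. For $\beta(D)=D\cdot L^{n-1}$ we have $c>0$, since $d_m$ is not $O(\rho^m)$.
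\end{proof}

For $\gamma\in\Aut(X)$ the form $\ell\circ\gamma^*$ is positive, so we may define
\begin{equation}
c(\gamma):=\lim_m\lambda^{-m}\ell(\gamma^*L_m)\geq0.
\end{equation}

\begin{lemma}\label{lem:index}
For any $\gamma_0,\dots,\gamma_n\in\Aut(X)$ there are $i\neq j$ with $c(\gamma_i\gamma_j^{-1})>0$.
\end{lemma}

\begin{proof}
Put $M^{(i)}=\lambda^{-m}\gamma_i^*L_m$ and $M=\sum_iM^{(i)}$. For some $j$ we have $M^{n-1}\cdot M^{(j)}\leq M^n/(n+1)$, so $M\geq\frac{n+1}nM^{(j)}$ by \eqref{eq:siu}. Applying $\ell\circ(\gamma_j^{-1})^*$ gives $\sum_{i\neq j}\lambda^{-m}\ell((\gamma_i\gamma_j^{-1})^*L_m)\geq1/n$. Now let $m\to\infty$.
\end{proof}

\subsection{The eigenvaluation}
Eigenvaluations were constructed in \cite{FJ07} for $\A^2$, in \cite{Abb23} for affine surfaces and in \cite{DaF21} for $\A^n$. The important point for us is (2) below, where we use $\lambda_1>\lambda_2$ and not only $\lambda_1^2>\lambda_2$.

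\begin{thm}\label{thm:val}
Suppose that $X$ has independent boundary. There are a valuation $\nu$ of $K$ and a component $E$ of $\ov X\setminus X$ such that $\lambda^{-m}\ord_E(L_m)$ has a positive limit and the following holds.
\begin{enumerate}
\item $\nu(L)=1$, $\nu(Q\circ f)=\lambda\nu(Q)$ for all $Q\in K$, and $\nu(P)\leq0$ for all $P\in A\setminus\{0\}$.
\item The residue field of $\nu$ is $\C$. If $\nu(Q)\geq0$, then for all large $m$ the restriction of $Q\circ f^m$ to $E$ is constant, equal to the residue $\res(Q)$.
\item There is $C>0$ with $\nu(\partial_aQ)\geq\nu(Q)-C$ for all $a$ and $Q$.
\item If $\gamma\in\Aut(X)$, then $\lambda^{-m}\nu(\gamma^*L_m)\to c(\gamma)$. If $c(\gamma)>0$, then $\lambda^{-m}\nu(Q\circ f^m\circ\gamma)\to c(\gamma)\nu(Q)$ for all $Q\in K^\times$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a model $Y$ and let $E$ be a component of $\ov X\setminus X$. By hypothesis there is a linear form $\beta_E$ on $\NS(Y)_\R$ with $\ord_E(D)=\beta_E(D_Y)$ for all $D$ at infinity. The pseudo-effective cone of $Y$ contains no line, so $\beta_E$ is a difference of positive forms. By Proposition \ref{prop:spectral}, $\lambda^{-m}\ord_E(D_m)\to\theta_E\,\ell(D)$ for some number $\theta_E$. Since
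\[
d_m=\sum_E\ord_E(L_m)\,(E\cdot L^{n-1}),
\]
we can choose $E$ with $\theta_E>0$. The same formula shows that
\begin{equation}\label{eq:degree}
P\in A_\delta\quad\Longrightarrow\quad P\circ f^m\in A_{\delta d_m}.
\end{equation}

For large $m$ put $w_m(Q)=\ord_E(Q\circ f^m)/\ord_E(L_m)$. A nonzero element of $A_\delta$ satisfies $|\ord_E|\leq C\delta$, so $w_m(Q)$ is bounded for each $Q\in K^\times$. By \eqref{eq:DQs}, $\min(w_m(Q)^+,s)$ tends to $\ell(D(Q,s))$. Taking $s$ large and applying this to $Q^{\pm1}$, we see that $w_m$ converges pointwise to a valuation $\nu$. Moreover
\begin{equation}\label{eq:nul}
\nu(D)=\ell(D)
\end{equation}
whenever $D$ is at infinity and is a linear combination of divisors $N_\Phi$.

(1) The first two assertions are clear. Suppose that $P\in A\setminus\{0\}$ and $\nu(P)>0$. The divisor $N_P$ is at infinity and is linearly equivalent to $N_{1/P}$. This gives the contradiction
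\[
0=\nu(N_P)=\ell(N_{1/P})\geq\ell(D(P,1))=\min(\nu(P),1)>0.
\]

(2) Put $N=N_Q$. Since $L_m$ is effective,
\[
\ord_E(L_m)\,(N_m\cdot L^{n-2}\cdot E)\leq N_m\cdot L_m\cdot L^{n-2}=O(\deg_2(f^m))=o(\lambda^m).
\]
So the integer $N_m\cdot L^{n-2}\cdot E$ is zero for large $m$. As $L$ is ample on $E$, this means that $Q\circ f^m$ restricts to a constant $c_m\in\P^1(\C)$ on $E$.

Suppose that $\nu(Q-c)=0$ for all $c\in\C$. Let $Q'=Q-c_m$, or $Q'=1/Q$ if $c_m=\infty$. Put $s=1/\ord_E(L_m)$ and $D=D(Q',s)$. By \eqref{eq:DQs}, $D$ is a difference of two nef classes $\leq N+L$, it satisfies $0\leq D\leq sL$, and $\ord_E(D_m)=1$. By \eqref{eq:nul}, $\ell(D)=0$. Proposition \ref{prop:spectral}(2) gives
\[
1\leq C\sqrt s\,\rho^m=O\big((\rho^2/\lambda)^{m/2}\big),
\]
which is false for large $m$. So if $\nu(Q)\geq0$, there is $c\in\C$ with $\nu(Q-c)>0$. Then $w_m(Q-c)>0$ for large $m$, that is, $c_m=c$.

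(3) By \eqref{eq:deriv} and \eqref{eq:degree}, the invertible matrix $(q\,\partial_a(x_b\circ f^m))_{a,b\leq n}$ has entries in $A_{C\lambda^m}$. The entries of its inverse thus satisfy $\ord_E\geq-C'\lambda^m$. The chain rule gives $\ord_E((\partial_bQ)\circ f^m)\geq\ord_E(Q\circ f^m)-C''\lambda^m$, with $C''$ independent of $Q$.

(4) Put $\nu_m(Q)=\lambda^{-m}\nu(Q\circ f^m\circ\gamma)$. By \eqref{eq:nul} and Proposition \ref{prop:spectral}(1), we have $\nu_m(D)\to c(\gamma)\nu(D)$ for $D=L$ and for $D=D(Q^{\pm1},s)$. It remains to take $s>|\nu(Q)|$.
\end{proof}

\section{Periodic points and an invariant height}\label{sec:height}

In this section $k$ and $t$ are as in \S\ref{sec:fg}. We assume that $f$ and the components of $\ov X\setminus X$ are defined over $k$. Closed subsets are defined over the countable field $\ov k$. A sequence in $X(\ov k)$ is \emph{generic} if every proper closed subset contains only finitely many of its terms. By countability, every Zariski dense subset of $X(\ov k)$ contains a generic sequence.

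\subsection{Boundedness of the height}
Matsuzawa and Sano \cite{MS26} bound the height of the periodic orbits of a cohomologically hyperbolic map which stay in a suitable open set. We need a bound without this condition on the orbit.

\begin{prop}\label{prop:bounded}
There is a proper closed $f$-invariant subset of $X$ outside which the periodic points in $X(\ov k)$ have bounded height.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:rec} and \ref{lem:arith}, there is a proper closed subset $W$ such that
\begin{equation}\label{eq:b1}
\alpha^{-1}h(f(y))+\tfrac12h(f^{-1}(y))\geq3h(y)-C\qquad\text{for }y\notin W.
\end{equation}
Fix a rational $\alpha'$ with $\lambda_2<\alpha'<\alpha$. If $V\subsetneq X$ is irreducible of dimension $e\geq1$, then $L_{-m}^e\cdot V\geq1$. By Lemma \ref{lem:bezout} and \eqref{eq:siu}, the class $\alpha'^mL_{-m}-L$ is big on $V$ for large $m$. By Lemma \ref{lem:arith} and Noetherian induction on $W$, there is $m_0$ such that
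\begin{equation}\label{eq:b2}
h(y)\leq\max_{1\leq m\leq m_0}\alpha'^mh(f^{-m}(y))+C\qquad\text{for }y\in W.
\end{equation}

Suppose that the proposition fails. Then there are periodic points $y_j$, each of maximal height in its orbit, such that $h(y_j)\to\infty$ and $y_j$ eventually leaves every proper invariant closed subset. After extraction, the limit $a_i=\lim_jh(f^i(y_j))/h(y_j)$ exists for all $i\in\Z$. We may also assume that, for each $i$ and each closed subset $V$, the relation $f^i(y_j)\in V$ is true for all large $j$ or false for all large $j$. Let $S(V)$ be the set of $i$ for which it is true.

If $V\neq X$, then $S(V)$ has density zero. This is the argument of \cite{BGT15}, by induction on $\dim V$, with $V$ irreducible. If $V$ is periodic, then $S(V)$ is empty. If not, then for any $r$ the set $V'=\bigcup_{m=1}^rV\cap f^{-m}(V)$ has smaller dimension, and the elements of $S(V)\setminus S(V')$ are more than $r$ apart.

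Put $S=S(W)$. We have $a_i\leq1=a_0$. Since $f^{\pm1}$ are polynomial, there is $\delta\geq 1$ with $\delta^{-1}a_i\leq a_{i-1}\leq\delta a_i$. In particular $a_i>0$. By \eqref{eq:b1}, the alternative \eqref{eq:alt} holds at every $i\notin S$.

We claim that $a_{i-1}\geq2a_i$ if $[i,i+m_0]$ does not meet $S$. Otherwise $a_{l+1}\geq\alpha a_l$ for $l=i,i+1,\dots$, until $l$ reaches the next element $i'$ of $S$. This element exists because the sequence is bounded, and $i'>i+m_0$. So $a_{i'}\geq\alpha^ma_{i'-m}$ for $1\leq m\leq m_0$, which contradicts \eqref{eq:b2}.

Thus $a_{i-1}/a_i\geq2$ outside a set of density zero, and $a_{i-1}/a_i\geq\delta^{-1}$ for all $i$. Hence $a_i\to\infty$ as $i\to-\infty$, a contradiction.
\end{proof}

\subsection{The height of a rational function}
The first part of the next theorem is an equidistribution statement. Its proof is Yuan's variational argument, run along a sequence of larger and larger divisors as in \cite{BS24}. For a monomial map, $h_f$ is a Mahler measure, and the second part is an analogue of the bound for the leading coefficient of a polynomial by its Mahler measure.

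\begin{thm}\label{thm:height}
There is a function $h_f:k(X)\to\R_{\geq0}$ with the following properties.
\begin{enumerate}
\item For every generic sequence $(y_j)$ of periodic points of $f$ and every $Q\in k(X)$, we have $h(Q(y_j))\to h_f(Q)$.
\item If $X$ has independent boundary, there is $C>0$ such that every $Q\in k(X)$ with $\nu(Q)\geq0$ satisfies $\res(Q)\in k$ and
\begin{equation}\label{eq:residue}
h(\res(Q))\leq C\,h_f(Q).
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
Let $\ov L=\ov N_{(x_1,\dots,x_{n'})}$ and $\ov L_m=(f^m)^*\ov L$. By Lemmas \ref{lem:rec} and \ref{lem:arith}, $\frac52\ov L\preceq\ov L_1+\ov L_{-1}+C$. The Laurent polynomial
\[
\frac{T^m+T^{-m}-2^m-2^{-m}}{T+T^{-1}-5/2}=T^{1-m}\cdot\frac{T^m-2^m}{T-2}\cdot\frac{T^m-2^{-m}}{T-2^{-1}}
\]
has nonnegative coefficients, whose sum is at most $2^{m+1}$. We evaluate it at $f^*$ and apply it to this inequality. Writing $\ov M=\ov L_m+\ov L_{-m}$, which depends on $m$, we get $2^m\ov L\preceq\ov M+2^{m+1}C$. So for every positive class $\ov N$ there is a constant $C$, independent of $m$, with
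\begin{equation}\label{eq:inradius}
\ov N\preceq C2^{-m}\,\ov M+C.
\end{equation}

Generic sequences $(y_j)$ of periodic points exist by \cite[Theorem 1.13]{Xie24}. By Proposition \ref{prop:bounded} there is a constant $B$ such that each of them satisfies $\limsup_jh_{\ov M}(y_j)\leq B$ for all $m$. Put $u_i=\langle\ov M^{n+1-i}\cdot\ov N^i\rangle/M^n$. Lemma \ref{lem:arith}(3), applied to $\ov M$ and a constant, gives $u_0\leq(n+1)B$. By \eqref{eq:inradius},
\[
u_i\leq C2^{-m}u_{i-1}+C\,\frac{M^{n+1-i}\cdot N^{i-1}}{M^n}\leq C2^{-m}u_{i-1}+C(C2^{-m})^{i-1}.
\]
Hence $u_1=O(1)$, and $u_i=O(2^{-m})$ for $i\geq2$. Fix a nonprincipal ultrafilter on the positive integers, and let $I(\ov N)$ be the limit of $u_1$ along it. If $\ov N$ is a constant $b$, then $I(\ov N)=b$. We put $h_f(Q)=I(\ov N_Q)$.

(1) Let $\ov N,\ov N'$ be positive classes with $I(\ov N)>I(\ov N')$, and fix an integer $s\geq1$. The estimates above, applied to $\ov N+\ov N'$, give
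\[
\frac{\langle(\ov M+s\ov N)^{n+1}\rangle-(n+1)\langle(\ov M+s\ov N)^n\cdot s\ov N'\rangle}{M^n}\geq(n+1)s\,\frac{\langle\ov M^n\cdot(\ov N-\ov N')\rangle}{M^n}-O(2^{-m}).
\]
This is positive for a suitable $m$, and then $s\ov N'\preceq\ov M+s\ov N$. So $\limsup_j(h_{\ov N'}-h_{\ov N})(y_j)\leq B/s$, and $s$ is arbitrary. Taking for $\ov N$, and then for $\ov N'$, a constant, we obtain (1).

(2) We have $\res(Q)\in k$ by Theorem \ref{thm:val}(2). Keep one term in the expansion of $\ov M^n$ and pull back by $f^m$:
\[
\langle\ov M^n\cdot\ov N_Q\rangle\geq\langle\ov L_m\cdot\ov L_{-m}^{n-1}\cdot\ov N_Q\rangle=\langle\ov L_{2m}\cdot\ov L^{n-1}\cdot\ov N_{Q\circ f^m}\rangle.
\]
The canonical section of $\ov L_{2m}$ has norm $\leq1$ and vanishes to order $\ord_E(L_{2m})$ along the closure of $E$. All the other factors are nef, so the product is at least the contribution of this component. For large $m$, the restriction of $\ov N_{Q\circ f^m}$ to it is $\ov N_{\res(Q)}$. By the projection formula,
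\[
\langle\ov M^n\cdot\ov N_Q\rangle\geq\ord_E(L_{2m})\,(L^{n-1}\cdot E)\,h(\res(Q)).
\]
Finally $M^n=\sum_j\binom nj\deg_j(f^{2m})=O(\lambda^{2m})$, whereas $\lambda^{-2m}\ord_E(L_{2m})$ has a positive limit.
\end{proof}

By (1), the function $h_f$ extends $h$ and satisfies \eqref{eq:heights}. It depends only on $\Per(f)$, $k$ and $t$, so it is defined for every loxodromic automorphism.

\begin{dfn}
Let $\Gamma$ be the group of all $\gamma\in\Aut(X)$ with the following property: for every sufficiently large finitely generated field $k$ and every transcendence basis $t$ of $k$, we have $h_f(Q\circ\gamma)=h_f(Q)$ for all $Q\in k(X)$.
\end{dfn}

\begin{cor}\label{cor:gamma}
If $\gamma(\Per(f))\cap\Per(f)$ is Zariski dense, then $\gamma\in\Gamma$. If $g$ is loxodromic and $\Per(f)\cap\Per(g)$ is Zariski dense, then $g\in\Gamma$.
\end{cor}

\begin{proof}
In the first case, choose a generic sequence $(y_j)$ such that $y_j$ and $\gamma(y_j)$ are periodic, and apply Theorem \ref{thm:height}(1) to both sequences. In particular $h_f$ is $f$-invariant. In the second case, a generic sequence of common periodic points gives $h_f=h_g$, and $h_g$ is $g$-invariant.
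\end{proof}

\section{Formal B\"ottcher coordinates}\label{sec:bottcher}

From now on $X$ is not exceptional. It has independent boundary by Proposition \ref{prop:torus}, so Theorem \ref{thm:val} applies.

\subsection{Construction}
Let $\widehat K$ be the completion of $(K,\nu)$. The automorphism $\sigma(Q)=Q\circ f$ and the derivations $\partial_a$ extend to $\widehat K$ by continuity. The value group $\Lambda\subset\R$ is nonzero, has finite rational rank and is stable under multiplication by $\lambda$. So $\lambda$ is a root of an irreducible polynomial $R=\sum r_iT^i\in\Z[T]$. No root of $R$ is zero or a root of unity. Write $-1/R(T)=\sum_{j\geq0}b_jT^j$, with $b_j\in\Q$.

For $\phi\in\widehat K^\times$ put $\phi^R=\prod_i\sigma^i(\phi)^{r_i}$, so that $\nu(\phi^R)=0$. The group of \emph{B\"ottcher coordinates} is
\[
\cB:=\{\phi\in\widehat K^\times:\phi^R\in\C^\times\}.
\]
Let $P\in K^\times$. Since the residue field is $\C$, we can write $P^R=c_P(1+\epsilon)$ with $c_P\in\C^\times$, $\epsilon\in K$ and $\nu(\epsilon)>0$. The product
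\begin{equation}\label{eq:bottcher}
\phi_P:=P\prod_{j\geq0}(1+\epsilon\circ f^j)^{b_j}
\end{equation}
converges in $\widehat K$, and $\phi_P^R=c_P$. For a H\'enon map this is the function of Hubbard and Oberste-Vorth \cite{HO94}.

If $\phi\in\cB$ and $\nu(\phi)=0$, write $\phi=c\exp(\xi)$ with $\nu(\xi)>0$. Then $\sum r_i\sigma^i(\xi)=0$. This forces $\xi=0$, for otherwise $r_0\xi$ would have smaller valuation than all the other terms. So every element of $\cB$ is a constant multiple of some $\phi_P$, and $\cB/\C^\times\simeq\Lambda$ has finite rank. Consequently the field
\[
K_\cB:=K\left(\partial_a\phi/\phi\ :\ \phi\in\cB,\ 1\leq a\leq n\right)\subset\widehat K
\]
is finitely generated. By the chain rule, $\sigma(K_\cB)=K_\cB$.

\begin{prop}\label{prop:transc}
The field $K_\cB$ is not algebraic over $K$.
\end{prop}

\begin{proof}
Suppose that it is. Let $K'$ be its Galois closure over $K$ and $X'$ the normalisation of $X$ in $K'$. Then $\sigma$ extends to $K'$, so $f$ lifts to $X'$ and to its functorial resolution $U$. Choose $P\in A$ with $\nu(P)<0$. The forms $\omega_m=d\log\sigma^m(\phi_P)$, for $m\in\Z$, are closed rational $1$-forms on $U$. They satisfy $f^*\omega_m=\omega_{m+1}$ and $\sum r_i\omega_{m+i}=0$.

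They span a finite dimensional space, so their polar divisors in $U$ form a finite set, permuted by $f$. Along such a divisor, the residue of $\omega_m$ is a periodic function of $m$ which satisfies the recurrence defined by $R$. Hence it is zero.

For large $m$, Theorem \ref{thm:val}(3) gives
\[
\omega_m=d\log(P\circ f^m)+\sum_{a=1}^n\eta_a\frac{dx_a}{x_a},\qquad\eta_a\in K_\cB,\quad\nu(\eta_a)>0.
\]
Extend $\nu$ to $K'$, and take a model of $X'$ on which the $\eta_a$ and $P\circ f^m$ are morphisms to $\P^1$. Let $w$ be a divisorial valuation with the same centre as $\nu$ on this model. Then $w(\eta_a)>0$ and $w(P\circ f^m)<0$. So $w$ lies at infinity, and the residue of $\omega_m$ along $w$ is $w(P\circ f^m)\neq0$.

On a smooth completion of $U$ where $w$ appears, the residue divisor of $\omega_m$ is therefore nonzero and supported in the boundary. It is numerically trivial by the residue theorem. So $X'$ does not have independent boundary, and $X$ is exceptional by Corollary \ref{cor:torus}. This is a contradiction.
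\end{proof}

\subsection{The action of $\Gamma$}
Fix $P$ and $\epsilon$ as above. We call $\gamma\in\Aut(X)$ \emph{admissible} if $c(\gamma)>0$ and $\nu(\epsilon\circ f^j\circ\gamma)>0$ for all $j\geq0$. These valuations then tend to infinity by Theorem \ref{thm:val}(4). So, although $\gamma$ need not act on $\widehat K$, we can define
\begin{equation}\label{eq:compose}
\phi_P[\gamma]:=(P\circ\gamma)\prod_{j\geq0}(1+\epsilon\circ f^j\circ\gamma)^{b_j}\in\widehat K^\times.
\end{equation}

\begin{prop}\label{prop:monomial}
If $\gamma\in\Gamma$ is admissible, then $\phi_P[\gamma]\in\cB$.
\end{prop}

\begin{proof}
For $m\geq0$ the map $f^m\gamma$ is admissible. Write
\[
\phi_P[f^m\gamma]^R=c_m\exp(\xi_m),\qquad c_m\in\C^\times,\quad\nu(\xi_m)>0.
\]
We must show that $\xi_0=0$. By the definition of the $b_j$, we have $\prod_i\phi_P[f^{m+i}\gamma]^{r_i}=c_P$. Hence $\sum_ir_i\xi_{m+i}=0$ for all $m\geq0$. Suppose that $\xi_0\neq0$. The $\xi_m$ span a finite dimensional $\Q$-vector space, so there is $S\in K^\times$ with $\nu(S)=\min_m\nu(\xi_m)$. The numbers $e_m=\res(\xi_m/S)$ are not all zero, and $\sum_ir_ie_{m+i}=0$.

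Consider the rational functions
\[
Q_m=(P\circ f^m\circ\gamma)^R=\prod_i(P\circ f^m\circ\gamma\circ f^i)^{r_i}.
\]
By \eqref{eq:compose}, $Q_m/(c_m\exp\xi_m)$ tends to $1$ in $\widehat K$. So for large $m$
\[
c_m=\res(Q_m),\qquad e_m=\res\left(\frac{Q_m/c_m-1}S\right).
\]
Choose $k$ so large that $P,S\in k(X)$ and $\gamma$ preserves $h_f$. Then $h_f(Q_m)\leq\sum_i|r_i|\,h_f(P)$. By \eqref{eq:residue}, $h(c_m)$ is bounded. By \eqref{eq:heights}, $h_f((Q_m/c_m-1)/S)$ is bounded. By \eqref{eq:residue} again, $h(e_m)$ is bounded.

Now $e_m=\sum_\mu a_\mu\mu^m$, where $\mu$ runs over the roots of $R$. Choose $\mu$ with $a_\mu\neq0$. Applying the polynomial $R(T)/(T-\mu)$ in the shift operator, we express $a_\mu R'(\mu)\mu^m$ as a fixed $\ov\Q$-linear combination of $e_m,e_{m+1},\dots$. So $h(\mu^m)=m\,h(\lambda)$ is bounded. This is absurd since $\lambda>1$.
\end{proof}

\section{Algebraicity and proof of the main theorems}\label{sec:alg}

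\subsection{An algebraicity criterion}
The criterion is a dimension count, in the tradition of the methods of Runge and Mahler; compare \cite{Xie22}. We do not know that the elements of $K_\cB$ are power series at a point of some model. The next lemma replaces this property.

\begin{lemma}\label{lem:count}
Let $V\subset K_\cB$ be a finite dimensional vector space, and let $V^m$ be the span of the products of $m$ of its elements. For every $B>0$, the valuation $\nu$ takes $O((m\log m)^n)$ values $\leq Bm$ on $V^m$.
\end{lemma}

\begin{proof}
By \eqref{eq:bottcher}, the field $K_\cB$ is generated by $A_1$ and finitely many series
\[
\sum_{j\geq j_0}z_j,\qquad z_j=b_j\frac{\partial_a(\epsilon\circ f^j)}{1+\epsilon\circ f^j}.
\]
By Theorem \ref{thm:val}(3), we can choose $j_0$ and $\kappa>0$ so that $\nu(z_j)\geq\kappa\lambda^j$. By \eqref{eq:deriv} and \eqref{eq:degree}, there are nonzero $q_j\in A_{C\lambda^j}$, common to all these series, with $q_jz_j\in A_{C\lambda^j}$. Clearing a denominator in $V$ shifts the values on $V^m$ by $O(m)$. So we may assume that $V$ is spanned by $A_1$ and these series.

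Modulo elements of valuation $>Bm$, an element of $V^m$ is then a finite sum of terms $P'z_{j_1}\cdots z_{j_l}$, with $P'\in A_m$ and $\sum_i\lambda^{j_i}\leq C'm$. Multiplication by
\[
\prod_{j:\ \lambda^j\leq C'm}q_j^{\lfloor C'm/\lambda^j\rfloor}
\]
sends all these terms into $A_{C''m\log m}$. So $V^m/(V^m\cap\{\nu>Bm\})$ has dimension $O((m\log m)^n)$. Elements with distinct values $\leq Bm$ are linearly independent in this quotient.
\end{proof}

We write $x=(x_1,\dots,x_n)$.

\begin{prop}\label{prop:runge}
Let $(\K,v)$ be a valued field over $\C$, and let $\cA\subset\K$ be a $\C$-subalgebra with $v\leq0$ on $\cA\setminus\{0\}$. For $i=1,2$, let $\iota_i:K_\cB\to\K$ be a $\C$-embedding with $\iota_i(A)\subset\cA$ and $v\circ\iota_i=c_i\nu$, where $c_i>0$. Suppose that the $2n$ elements $\iota_1(x),\iota_2(x)$ are algebraically independent. If $y\in K_\cB$ and $\iota_2(y)$ belongs to the field generated by $\cA$ and $\iota_1(K_\cB)$, then $y$ is algebraic over $K$.
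\end{prop}

\begin{proof}
Suppose that $y$ is transcendental over $K$. Let $u$ be a transcendence basis of $K_\cB/\C$ containing $x$. There is a tuple $z=(z_1,\dots,z_e)$ in $\cA$ such that $\iota_1(x),\iota_2(x),z$ are algebraically independent and $\iota_2(y)$ is algebraic over $\C(\iota_1(u),\iota_2(x),z)$. So the homomorphism
\[
\iota:\cR=\C[u]\otimes\C[x,y]\otimes\C[T_1,\dots,T_e]\longrightarrow\K,
\]
given by $\iota_1$, $\iota_2$ and $T_i\mapsto z_i$, kills some $\Psi\neq0$.

Equip the three factors of $\cR$ with $c_1\nu$, with $c_2\nu$, and with the monomial valuation of weights $v(z_i)$. Let $v'$ be the order function of the tensor product filtration. Its graded ring is a tensor product of domains over $\C$, hence a domain. So $v'$ is a valuation on $\cR$. By construction $v\circ\iota\geq v'$.

Let $\cR_m$ be the space of elements of degree $\leq m$ in each of the three factors, and put
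\[
\chi(m,\tau)=\dim\cR_m/(\cR_m\cap\{v'>\tau\}).
\]
The residue field of $\nu$ is $\C$, so each of the first two factors of $\cR_m$ has a basis whose elements have distinct valuations. In the third factor we take the monomials. All these basis elements have valuation $\geq-Cm$, and $\chi(m,\tau)$ is the number of triples of them with total valuation $\leq\tau$. By Lemma \ref{lem:count},
\begin{equation}\label{eq:upper}
\chi(m,\tau)=O\left(m^{2n+e}(\log m)^{2n}\right)\qquad\text{for }\tau=O(m).
\end{equation}

Let $U_m\subset\cR_m$ be the subspace of polynomials in $x\otimes1$, $1\otimes x$ and the $T_i$. Then $\dim U_m\geq\kappa m^{2n+e}$ with $\kappa>0$, and $\iota$ embeds $U_m$ in $\cA$. Choose $\delta\geq1$ with $\Psi\in\cR_\delta$, and put $s=v'(\Psi)$. Let $\tau\geq0$, $a\in U_m$ and $b\in\cR_{m-\delta}$. If $v'(a+\Psi b)>\tau$, then $v(\iota(a))>0$. So $a=0$, and then $v'(b)>\tau-s$. This proves
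\[
\chi(m,\tau)\geq\dim U_m+\chi(m-\delta,\tau-s)\qquad\text{for }\tau\geq0,\ m\geq\delta.
\]
Start from $\tau=m|s|$ and apply this $\lfloor m/2\delta\rfloor$ times. We get $\chi(m,m|s|)\geq\kappa'm^{2n+e+1}$ for large $m$, with $\kappa'>0$. This contradicts \eqref{eq:upper}.
\end{proof}

\subsection{The group $\Gamma$ is virtually cyclic}
Let $\Gamma_0$ be the subgroup of those $\gamma\in\Gamma$ for which $Q\mapsto\nu(Q\circ\gamma)$ is a positive multiple of $\nu$. By Theorem \ref{thm:val}(4), the multiplier is $c(\gamma)$. We have $f\in\Gamma_0$ and $c(f)=\lambda$.

\begin{prop}\label{prop:finite}
The following subsets $\Sigma$ of $\Gamma$ are finite:
\begin{enumerate}
\item $\{f^j\gamma_0f^{-j}:j\geq0\}$, where $\gamma_0\in\Gamma$ and $c(\gamma_0)>0$;
\item $\{\gamma\in\Gamma_0:1\leq c(\gamma)<\lambda\}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:transc}, we can choose $P$ so that one of the elements $y_b=\partial_b\phi_P/\phi_P$ is transcendental over $K$. Let $\epsilon$ be as in \eqref{eq:bottcher}. Suppose that $\Sigma$ is infinite. In case (1) we have
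\begin{equation}\label{eq:conj}
\nu(Q\circ f^j\gamma_0f^{-j})=\lambda^{-j}\nu(Q\circ f^j\circ\gamma_0)\longrightarrow c(\gamma_0)\nu(Q).
\end{equation}
So, after discarding the first few values of $j$, there is $\kappa>0$ with
\begin{equation}\label{eq:unif}
\nu(\epsilon\circ f^i\circ\gamma)\geq\kappa\lambda^i\qquad\text{for all }i\geq0,\ \gamma\in\Sigma.
\end{equation}
In case (2) this is clear. In particular all the elements of $\Sigma$ are admissible.

\emph{Step 1: the graphs are Zariski dense.} Let $Z\subset X\times X$ be the closure of the union of the graphs of the elements of $\Sigma$. Since $f\Sigma f^{-1}\subset\Sigma$, the automorphism $f\times f$ maps $Z$ into itself, hence onto itself. Some component of $Z$ contains infinitely many graphs. It is periodic, it dominates both factors and its dimension is $>n$. By Proposition \ref{prop:prim}, $Z=X\times X$. As $X\times X$ is irreducible, there is an ultrafilter $\mathcal U$ on $\Sigma$ such that, for every proper closed subset of $X\times X$, the set of $\gamma$ whose graph is not contained in it belongs to $\mathcal U$. This ultrafilter is nonprincipal. In both cases there is $c>0$ with $\lim_{\mathcal U}\nu(Q\circ\gamma)=c\,\nu(Q)$ for all $Q\in K$.

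\emph{Step 2: a valued field.} For a family $(z_\gamma)_{\gamma\in\Sigma}$ in $\widehat K$, put $v((z_\gamma))=\lim_{\mathcal U}\nu(z_\gamma)$. The families with $v>-\infty$, modulo those with $v=+\infty$, form a valued field. Let $\K$ be its completion. Let $\cA\subset\K$ be the subalgebra coming from families of elements of $A$. By Theorem \ref{thm:val}(1), a family in $A$ whose terms are nonzero on a set of $\mathcal U$ satisfies $v\leq0$. So $v\leq0$ on $\cA\setminus\{0\}$.

Let $\iota_1:\widehat K\to\K$ be given by constant families. Let $\iota_2:\widehat K\to\K$ be the continuous extension of $Q\mapsto(Q\circ\gamma)_\gamma$. Then $v\circ\iota_1=\nu$, $v\circ\iota_2=c\nu$ and $\iota_i(A)\subset\cA$. By the choice of $\mathcal U$, a nonzero polynomial in $\iota_1(x),\iota_2(x)$ comes from a family in $A$ whose terms are nonzero on a set of $\mathcal U$. Thus these $2n$ elements are algebraically independent.

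\emph{Step 3: the relation.} With $q$ as in \eqref{eq:deriv}, put $J_{ab}=(q\,\partial_a(x_b\circ\gamma))_\gamma$ for $1\leq a,b\leq n$. By Theorem \ref{thm:val}(3), these families define elements of $\cA$. The determinant of $J$ comes from a family of nonzero elements of $A$, so it is nonzero. We claim that
\begin{equation}\label{eq:chain}
\sum_bJ_{ab}\,\iota_2(y_b)=\left(q\,\frac{\partial_a\phi_P[\gamma]}{\phi_P[\gamma]}\right)_\gamma.
\end{equation}
If the products \eqref{eq:bottcher} and \eqref{eq:compose} are truncated at $j<l$, their logarithmic derivatives lie in $K$, and this is the chain rule. By \eqref{eq:unif} and Theorem \ref{thm:val}(3), truncation changes each term of the family on the right by an element of valuation $\geq\kappa\lambda^l-C$, with $C$ independent of $\gamma$ and $l$. Letting $l\to\infty$ proves \eqref{eq:chain}.

Choose $\phi_1,\dots,\phi_r\in\cB$ giving a basis of $(\cB/\C^\times)\otimes\Q$. By Proposition \ref{prop:monomial}, each $\partial_a\phi_P[\gamma]/\phi_P[\gamma]$ is a linear combination of the $\partial_a\phi_i/\phi_i$, with rational coefficients depending on $\gamma$. A family of rational numbers defines an element of $\cA$. So the right side of \eqref{eq:chain} lies in the field generated by $\cA$ and $\iota_1(K_\cB)$. As $J$ is invertible, so does every $\iota_2(y_b)$. By Proposition \ref{prop:runge}, all the $y_b$ are algebraic over $K$. This contradicts the choice of $P$.
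\end{proof}

\begin{thm}\label{thm:cyclic}
The subgroup $\langle f\rangle$ has finite index in $\Gamma$.
\end{thm}

\begin{proof}
Every coset of $\langle f\rangle$ in $\Gamma_0$ meets the set (2) of Proposition \ref{prop:finite}. So $\langle f\rangle$ has finite index in $\Gamma_0$. Let $\gamma\in\Gamma$ with $c(\gamma)>0$. By Proposition \ref{prop:finite}(1), $\gamma$ commutes with $f^N$ for some $N\geq1$. Letting $j$ run over the multiples of $N$ in \eqref{eq:conj}, we get $\gamma\in\Gamma_0$. By Lemma \ref{lem:index}, the index of $\Gamma_0$ in $\Gamma$ is at most $n$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
The implication $(3)\Rightarrow(2)$ is clear, and $(2)\Rightarrow(1)$ follows from the Zariski density of $\Per(f)$. Assume (1). After replacing $f$ by a nonzero power, we are in the setting of the previous sections. By Corollary \ref{cor:gamma}, $g\in\Gamma$. By Theorem \ref{thm:cyclic}, $g^M=f^N$ for some $M\geq1$ and $N\in\Z$. Since $g$ has infinite order, $N\neq0$. \qed

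\subsection{Proof of Theorems \ref{B} and \ref{C}}
By Theorem \ref{thm:cyclic}, there is $N\geq1$ such that $\langle f^N\rangle$ is normal in $\Gamma$. So every $\gamma\in\Gamma$ satisfies $\gamma f^N\gamma^{-1}=f^{\pm N}$. A relation of this form implies that $\gamma$ preserves the dense set $\Per(f)$. Conversely, if $\gamma(\Per(f))\cap\Per(f)$ is dense, then $\gamma\in\Gamma$ by Corollary \ref{cor:gamma}. Both conditions of Theorem \ref{B} thus define the group $\Gamma$, and Theorem \ref{B} follows.

The centraliser of $f$ is contained in $\Gamma$, so it is virtually cyclic. Finally, let $G\subset\Aut(X)$ be a group containing $f$, and suppose that the union of its finite orbits is Zariski dense. This union is contained in $\gamma(\Per(f))\cap\Per(f)$ for every $\gamma\in G$. Hence $G\subset\Gamma$, and $G$ is virtually cyclic. This proves Theorem \ref{C}. \qed

\begin{thebibliography}{Abb24}

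\bibitem[Abb23]{Abb23} M. Abboud, \emph{On the dynamics of endomorphisms of affine surfaces}, arXiv:2311.18381.

\bibitem[Abb24]{Abb24} M. Abboud, \emph{Rigidity of periodic points for loxodromic automorphisms of affine surfaces}, arXiv:2406.11510.

\bibitem[Abr94]{Abr94} D. Abramovich, \emph{Subvarieties of semiabelian varieties}, Compositio Math. 90 (1994).

\bibitem[BD11]{BD11} M. Baker and L. DeMarco, \emph{Preperiodic points and unlikely intersections}, Duke Math. J. 159 (2011).

\bibitem[BS24]{BS24} F. Balla\"y and M. Sombra, \emph{Approximation of adelic divisors and equidistribution of small points}, arXiv:2407.14978.

\bibitem[BP98]{BP98} E. Bedford and V. Pambuccian, \emph{Dynamics of shift-like polynomial diffeomorphisms of $\C^N$}, Conform. Geom. Dyn. 2 (1998).

\bibitem[BGT15]{BGT15} J. Bell, D. Ghioca and T. Tucker, \emph{The dynamical Mordell--Lang problem for Noetherian spaces}, Funct. Approx. Comment. Math. 53 (2015).

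\bibitem[CD24]{CD24} S. Cantat and R. Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, Compos. Math. 160 (2024).

\bibitem[DaF21]{DaF21} N.-B. Dang and C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. 194 (2021).

\bibitem[Duj26]{Duj26} R. Dujardin, \emph{Polynomial automorphisms of $\C^2$ with the same equilibrium measure}, arXiv:2610.37600.

\bibitem[DuF17]{DuF17} R. Dujardin and C. Favre, \emph{The dynamical Manin--Mumford problem for plane polynomial automorphisms}, J. Eur. Math. Soc. 19 (2017).

\bibitem[FG22]{FG22} C. Favre and T. Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Princeton University Press, 2022.

\bibitem[FJ07]{FJ07} C. Favre and M. Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[FW12]{FW12} C. Favre and E. Wulcan, \emph{Degree growth of monomial maps and McMullen's polytope algebra}, Indiana Univ. Math. J. 61 (2012).

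\bibitem[GZ26]{GZ26} T. Gauthier and Y. Zhang, \emph{The dynamical Manin--Mumford conjecture for automorphisms of H\'enon type}, arXiv:2611.28843.

\bibitem[HO94]{HO94} J. Hubbard and R. Oberste-Vorth, \emph{H\'enon mappings in the complex domain I}, Publ. Math. IH\'ES 79 (1994).

\bibitem[Iit82]{Iit82} S. Iitaka, \emph{Algebraic geometry}, Graduate Texts in Mathematics 76, Springer, 1982.

\bibitem[Lam01]{Lam01} S. Lamy, \emph{L'alternative de Tits pour $\Aut[\C^2]$}, J. Algebra 239 (2001).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MS26]{MS26} Y. Matsuzawa and K. Sano, \emph{On the height boundedness of periodic and preperiodic points of dominant rational self-maps on projective varieties}, arXiv:2603.09010.

\bibitem[MW22]{MW22} Y. Matsuzawa and L. Wang, \emph{Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps}, arXiv:2212.05804.

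\bibitem[Mor00]{Mor00} A. Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. 140 (2000).

\bibitem[Ser59]{Ser59} J.-P. Serre, \emph{Morphismes universels et diff\'erentielles de troisi\`eme esp\`ece}, S\'eminaire Chevalley 1958/59, expos\'e 11.

\bibitem[Vig26]{Vig26} G. Vigny, \emph{Rigidity of the Julia set for H\'enon--Sibony maps}, arXiv:2605.20935.

\bibitem[Xie22]{Xie22} J. Xie, \emph{Algebraicity criteria, invariant subvarieties and transcendence problems from arithmetic dynamics}, arXiv:2202.09032.

\bibitem[Xie24]{Xie24} J. Xie, \emph{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.

\bibitem[Yua08]{Yua08} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[YZ17]{YZ17} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).

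\end{thebibliography}
\end{document}
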